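\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title[Finite Rank Deformations]{On Finite Rank Deformations of Wigner Matrices: The Whole Phase Transition under the Optimal Tail Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
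\begin{abstract}
We determine the joint fluctuations of the largest eigenvalues of a Wigner matrix deformed by an arbitrary deterministic matrix of low rank. The eigenvalues of the deformation may be subcritical, critical, supercritical or unbounded, and its eigenvectors are unrestricted. For identically distributed entries the tail assumption is $s^4\P(|W_{12}|>s)\to0$, which is necessary. This extends results of Renfrew and Soshnikov and of Knowles and Yin, and shows that the critical laws of Bloemendal and Vir\'ag are universal.
\end{abstract}
\maketitle

\section{Introduction}

Renfrew and Soshnikov \cite{RS} found the fluctuations of the outliers of a deformed Wigner matrix with four moments, when the deformation has fixed eigenvalues and delocalized eigenvectors. In this paper we remove both restrictions on the deformation, reach the optimal condition on the entries, and follow the eigenvalues through the critical window.

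Let $X=N^{-1/2}W$ be an $N\times N$ real symmetric ($\F=\R$) or Hermitian ($\F=\C$) matrix. The entries $W_{ab}$, $a\le b$, are independent and centered, and their laws may depend on $a,b,N$. We assume that, for some constant $C_0$,
\begin{gather}
\E|W_{ab}|^2=1,\qquad \P(|W_{ab}|>s)\le C_0s^{-4}\quad(a<b,\ s>0),\qquad \E W_{aa}^2\le C_0,\label{H1}\\
\max_{a,b}|X_{ab}|\to0\quad\text{in probability}.\label{H2}
\end{gather}
In the Hermitian case we also assume $\E W_{ab}^2=0$ for $a<b$. The hypotheses of \cite{RS}, with variance one, imply these. If the off-diagonal entries have one fixed law and the diagonal entries have another, of finite variance, then the tail bound in \eqref{H1} together with \eqref{H2} amounts to
\begin{equation}\label{LYc}
\lim_{s\to\infty}s^4\,\P(|W_{12}|>s)=0 .
\end{equation}
Lee and Yin \cite{LY} showed that \eqref{LYc} is equivalent to Tracy--Widom fluctuations for $X$. We put
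\[
m_4:=1+\max_{a<b}\E|W_{ab}|^4\mathbf 1_{\{|W_{ab}|\le\sqrt N\}}\le C\log N,\qquad (M_3)_{ab}:=(1-\delta_{ab})\,\E|W_{ab}|^2W_{ab}.
\]
By a \emph{Gaussian matrix} we mean a GOE (GUE) matrix, of any size, with off-diagonal variance $1/N$. Eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ are listed in decreasing order. The Stieltjes transform of the semicircle law is $g(z)=(z-\sqrt{z^2-4})/2$, and $g+1/g=z$.

The deformation is $A=V\Theta V^*$, where $V$ is a deterministic $N\times r$ matrix over $\F$ with $V^*V=I$, and $\Theta$ is self-adjoint with eigenvalues $\theta_1\ge\dots\ge\theta_r$. All of these may depend on $N$. We set $\theta_i=0$ for $i>r$.

A fixed $\theta_i>1$ produces an outlier near $\rho_i:=\theta_i+1/\theta_i$, and the transition takes place in the window $\theta_i-1=O(N^{-1/3})$ \cite{BBP,P}. The fluctuations of outliers were studied in \cite{FP,CDF1,CDF,PRS,RS}. They depend on the law of the entries and on $V$. The main theorem of \cite{RS} concerns a fixed eigenvalue $\theta>1$ whose eigenvectors tend to zero in the $\ell^\infty$ norm. It states that the corresponding outliers, rescaled, are distributed as the eigenvalues of a GOE (GUE) matrix plus a deterministic matrix built from $M_3$.

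The most general results on outliers are due to Knowles and Yin \cite{KY1,KY2}. They allow arbitrary $V$, and assume subexponential tails, fixed rank and bounded $\|A\|$. They find the joint law of the outliers with $\theta_i-1\ge(\log N)^{C\log\log N}N^{-1/3}$. They also treat the remaining extreme eigenvalues when every $|\theta_i|$ stays at least that far from $1$. It is suggested in \cite{KY2} that the tail and norm assumptions can be relaxed.

In the critical window, the limit for Gaussian matrices was found by P\'ech\'e \cite{P} in the complex case and by Bloemendal and Vir\'ag \cite{BV} in general; see \cite{BGS,BWZ,LS} for recent descriptions. The moment method reaches critical deformations for symmetrically distributed entries with light tails \cite{FP,LZ}. For heavy tails, see \cite{D}, and see \cite{GHLZ} for laws of large numbers.

Our main result covers all regimes at once. The scale on which $\lambda_i(X+A)$ fluctuates in the Gaussian case is
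\[
\sigma_i:=\sqrt{\delta_i/N},\qquad\text{where}\quad\delta_i:=\min\{1,\max\{\theta_i-1,N^{-1/3}\}\}.
\]
Define the $r\times r$ matrices
\[
T_1:=V^*XV,\quad T_2:=V^*X^2V-I,\quad T_3:=N^{-3/2}V^*M_3V,\quad B:=(I+T_2-T_1^2)^{1/2}.
\]
Let $J$ denote the matrix whose columns are the first $r$ coordinate vectors, in any dimension. Let $G$ be a Gaussian matrix of size $N-r$, independent of $(T_1,T_2)$. The \emph{reference matrix} is
\begin{equation}\label{ref}
\wh X:=\begin{pmatrix}T_1&BJ^*\\ JB&G+JT_3J^*\end{pmatrix}.
\end{equation}
Thus $\wh X$ keeps the first step of the block tridiagonalization of $X$ started from $V$, and continues with a Gaussian matrix.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Assume \eqref{H1}--\eqref{H2} and $r\le N^c$. Then the laws of $X$ and $\wh X$ can be coupled so that, with probability tending to one,
\[
\big|\lambda_i(X+V\Theta V^*)-\lambda_i(\wh X+J\Theta J^*)\big|\le N^{-c}\sigma_i
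\]
simultaneously for all self-adjoint $\Theta$ and all $i\le N^c$.
\end{theorem}

The next two theorems make the limit explicit. In both, \eqref{H1}--\eqref{H2} hold and $r$ is fixed.

\begin{theorem}\label{crit}
Let $X^G$ be an $N\times N$ Gaussian matrix. There is a coupling under which, for every fixed $i$,
\[
\sigma_i^{-1}\big(\lambda_i(X+A)-\lambda_i(X^G+A)\big)=o_P(1)+O_P\big(\sqrt{m_4\delta_i}\big).
\]
In particular, suppose that $N^{1/3}(1-\theta_i)\to w_i\in(-\infty,\infty]$ for $i\le r$. Then, whatever $V$ is, the variables $N^{2/3}(2-\lambda_i(X+A))$ converge in finite dimensional distributions to the eigenvalues of the multivariate stochastic Airy operator of \cite{BV} with boundary condition $f'(0)=\operatorname{diag}(w_1,\dots,w_r)f(0)$.
\end{theorem}

\begin{theorem}\label{out}
Suppose that $N^{1/3}(\theta_p-1)\to\infty$ for some $p\le r$. Let $Z_2,Z_3,\dots$ be independent $r\times r$ GOE (GUE) matrices with off-diagonal variance one, independent of $(T_1,T_2)$, and put
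\[
\Theta_i:=\Theta+T_1+\theta_i^{-1}T_2+\theta_i^{-2}T_3+N^{-1/2}\sum_{k\ge2}\theta_i^{-k}Z_k .
\]
Then the vectors
\[
\Big(\frac{\lambda_i(X+A)-\rho_i}{\sigma_i}\Big)_{i\le p}\qquad\text{and}\qquad
\Big(\frac{(1-\theta_i^{-2})(\lambda_i(\Theta_i)-\theta_i)}{\sigma_i}\Big)_{i\le p}
\]
can be coupled so that their difference tends to zero in probability.
\end{theorem}

\begin{remark}
The condition on $\theta_p$ is exactly the condition that $\rho_p$ leaves the Tracy--Widom scale. No separation between the $\theta_i$ and no upper bound on them is needed. In the setting of \cite{RS}, the blocks of $\sqrt NT_1$ and $\sqrt NT_2$ on the eigenspace of $\theta$ are asymptotically independent GOE (GUE) matrices. The variances add up to $1+\theta^{-2}+\sum_{k\ge2}\theta^{-2k}=\theta^2/(\theta^2-1)$, in agreement with \cite[Theorem 1.3]{RS}.
\end{remark}

The tail condition cannot be weakened. The following is a variant of the necessity part of \cite{LY}.

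\begin{proposition}\label{nec}
Let the entries be independent and centered, with the variances in \eqref{H1}. Suppose that the off-diagonal entries have a fixed law violating \eqref{LYc}. Then $\limsup_N\P(\lambda_k(X+A)>L)>0$ for all fixed $k,r,L$ and every sequence $A$ of rank at most $r$.
\end{proposition}

The proof of Theorem \ref{main} has three steps. First we compare $X$ with a Gaussian matrix at the level of the log-determinant and of bilinear forms of the resolvent in delocalized vectors (Proposition \ref{flat}). The optimal isotropic law is not needed for heavy-tailed entries, because the required bound is built into the support of the test function. Next, one Schur complement removes both the large entries of $X$ and the large coordinates of $V$ (Proposition \ref{gen}). Neither step involves $\Theta$. Finally, a deterministic argument recovers the eigenvalues for all $\Theta$ at once (Lemma \ref{det}).

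Several ingredients are borrowed. The replacement method is that of \cite{TV,EYY}, and the decoupling formula is that of \cite{KKP}. The truncation follows \cite{LY}. Making only the rows on which $V$ is small Gaussian is an idea of \cite{KY1,KY2}. The reduction to an $r\times r$ determinant is standard \cite{BN}, and for Gaussian matrices \eqref{ref} is the first step of the band form in \cite{BV}.

Section 2 collects resolvent estimates. Section 3 contains the two comparison steps. The results above are proved in Section 4. The reduction to bounded entries and three elementary lemmas are in Section 5.

\section{Estimates on the resolvent}

\subsection{Notation}
Fix $\phi=10^{-3}$ and a sufficiently small absolute constant $\tau>0$, and assume $r\le N^{\tau/10}$. Constants in exponents are absolute and do not depend on $\tau$. An event holds \emph{with high probability} if its probability tends to one. It holds \emph{with overwhelming probability} if its probability is at least $1-N^{-D}$ for every $D$ and large $N$. We write $\xi\preceq\zeta$ if $|\xi|\le N^{C\tau}\zeta$ with overwhelming probability. Put
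\begin{gather*}
\kappa_0=N^{-2/3+\tau},\qquad x_0=2+\kappa_0/4,\qquad \ell=N^{-2/3-\tau},\qquad\eta=N^{-2/3-2\tau},\\
\kappa(z)=\min\{1,\max\{|z-2|,N^{-2/3}\}\},\qquad\Psi(z)=N^{-1/2}\kappa(z)^{-1/4}.
\end{gather*}
Then $N^{-1/2}\le\Psi\le N^{-1/3}$, $\Psi\le\sqrt\kappa$, and $|\Im g|\le C\sqrt\kappa$.

Let $\cE=\ell\mathbb Z\cap[2-\kappa_0,2+3\kappa_0]$. The \emph{edge points} are $E+iy$ with $E\in\cE$ and $y\in\{\eta,2\eta,\ell,2\ell\}$. Consider also the circles
\begin{equation}\label{circ}
|z|=3,\qquad |z-2-t|=t/2\quad(t=2,1,\tfrac12,\dots,\ t\ge\kappa_0).
\end{equation}
On each take the $m=2\lceil\log^2N\rceil$ points at the angles $\pi(2j+1)/m$. Let $\cZ$ consist of these points, the edge points and their conjugates. Then $|\cZ|\le N^{3\tau}$. On $\cZ$ we have $|z|\le5$, $1/6\le|g|\le1$ and $|\Im z|\ge N^{-4\tau}\kappa(z)$.

For a self-adjoint $Y$ let $R_Y(z)=(z-Y)^{-1}$ and $L_Y(z)=\sum_j\arg(z-\lambda_j(Y))$. Define
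\[
\cN^y_Y(E):=\frac1\pi\big(2L_Y(E+iy)-L_Y(E+2iy)\big)=\sum_j\chi\Big(\frac{E-\lambda_j(Y)}y\Big).
\]
Here $\chi'(x)=-6/(\pi(x^2+1)(x^2+4))$. So $\chi$ decreases from $1$ to $0$, and $\chi(x)=1-\chi(-x)\asymp x^{-3}$ for $x\ge1$. We call $Y$ \emph{admissible} if
\begin{itemize}
\item its spectrum lies in $[-11/5,x_0]$;
\item $\lambda_j(Y)\ge2-\kappa_0$ for $j\le2N^{\tau/10}$;
\item $\cN_Y^\ell\le N^{2\tau}$ on $\cE$.
\end{itemize}

Given an isometry $V$, let $Y'$ be the compression of $Y$ to the orthogonal complement of its range. The Schur complement is
\begin{equation}\label{herg}
K(z):=(V^*R_Y(z)V)^{-1}=z-V^*YV-\int\frac{d\nu(\lambda)}{z-\lambda},
\end{equation}
where $\nu$ is a positive matrix measure on the spectrum of $Y'$ of mass at most $\|Y\|^2$. For $\Im z>0$ we have $\Im K>0$ and
\begin{equation}\label{logdet}
L_Y(z)=L_{Y'}(z)+\Im\Tr\log K(z).
\end{equation}
This is Schur's determinant formula, with the branch fixed by letting $\Re z\to+\infty$. Adding $V\Theta V^*$ to $Y$ replaces $K$ by $K-\Theta$ and leaves $Y'$ unchanged. Hence, by Sylvester's law of inertia, for real $x>\lambda_1(Y')$,
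\begin{equation}\label{count}
\#\{j:\lambda_j(Y+V\Theta V^*)>x\}=\#\{j:\lambda_j(\Theta-K(x))>0\}.
\end{equation}

\subsection{Local laws}
A self-adjoint matrix $H$ of size $N'\in[N-N^{6\phi},N]$ is \emph{regular} if its entries are independent up to symmetry and centered, each entry is Gaussian or bounded by $CN^{-\phi}$, and for $a<b$
\[
\E|H_{ab}|^2=\frac1N,\quad\E|H_{ab}|^3\le\frac C{N^{3/2}},\quad\E|H_{ab}|^4\le\frac{C\log N}{N^2},\quad\E H_{aa}^2\le\frac CN .
\]
In the Hermitian case we also require $\E H_{ab}^2=0$. We quote two results.

\begin{proposition}[{\cite[Lemma 3.1 and Theorem 3.6]{LY}}]\label{LY}
Let $H$ be regular with $N'=N$, and let $\epsilon>0$. The following hold with overwhelming probability.
\begin{enumerate}
\item $|\lambda_j-\gamma_j|\le N^{\epsilon-2/3}\min(j,N+1-j)^{-1/3}$, where the $\gamma_j$ are the semicircle quantiles.
\item All entries of the unit eigenvectors are at most $N^{\epsilon-1/2}$ in modulus.
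\item $|R_{ab}(z)-g\delta_{ab}|\le N^\epsilon(N^{-\phi}+(N\Im z)^{-1/2})$ for $|\Re z|\le5$ and $N^{\epsilon-1}\le\Im z\le10$.
\end{enumerate}
\end{proposition}

The proofs in \cite{LY} are written for real symmetric matrices, and the Hermitian case is stated there to be analogous. We use both cases.

\begin{proposition}[{\cite[Theorems 2.12 and 2.15]{BEKYY}}]\label{iso}
Suppose in addition that the $\sqrt NH_{ab}$ have uniformly bounded moments of every order, and that the diagonal variances are those of a Gaussian matrix. Let $u,v$ be deterministic unit vectors. With overwhelming probability,
\[
|u^*(R(z)-g)v|\le N^\epsilon\Big(\sqrt{\frac{|\Im g|}{N\Im z}}+\frac1{N\Im z}\Big)
\]
for all $z$ as in (3), and $|u^*(R(x)-g)v|\le N^\epsilon\Psi(x)$ for all $x\in[2+N^{\epsilon-2/3},5]$.
\end{proposition}

The normalization in \cite{BEKYY}, and the case $N'<N$, differ from the above by a scalar factor $1+O(N^{-0.99})$. Such a factor changes $g$ by $o(\Psi)$ at all points that we use, so it does not affect what follows.

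Proposition \ref{iso} gives $u^*(R-g)v\preceq\Psi$ on $\cZ$. Proposition \ref{LY} gives, for every regular $H$,
\begin{equation}\label{apr}
\max_{a,b}|R_{ab}-g\delta_{ab}|\preceq N^{-\phi},\qquad\max_a\|Re_a\|^2\preceq N\Psi^2,\qquad\frac1N\Tr R-g\preceq\Psi
\end{equation}
on $\cZ$, and the last two bounds hold at $x_0$ as well. For the second one, use $|z-\lambda_j|\ge N^{-C\tau}|2+i\kappa-\lambda_j|$ and $N^{-1}\sum_j|2+i\kappa-\lambda_j|^{-2}\preceq\kappa^{-1/2}=N\Psi^2$. Rigidity also gives, with overwhelming probability,
\begin{equation}\label{rig}
\|H\|\le2+\kappa_0/8,\qquad\lambda_{\lceil N^{\tau/2}\rceil}(H)\ge2-\kappa_0,\qquad\cN_H^\ell\le N^{7\tau/4}\ \text{ on }\cE.
\end{equation}

Let $\Delta$ be self-adjoint and supported on $\{a,b\}^2$, with $\|\Delta\|\le CN^{-\phi}$. Then
\begin{equation}\label{neu}
R_{H+\Delta}=\sum_{k\ge0}(R\Delta)^kR .
\end{equation}
The series converges geometrically, because only a bounded $2\times2$ block of $R$ stands between two factors $\Delta$. In particular
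\begin{equation}\label{upd}
\|R_{H+\Delta}v\|\le\|Rv\|+(\|Re_a\|+\|Re_b\|)\big(|(Rv)_a|+|(Rv)_b|\big),
\end{equation}
and the first two bounds in \eqref{apr} survive when one entry of $H$ and its transpose are set to zero.

Call a vector $u$ \emph{flat} if $\|u\|\le2$ and $\|u\|_\infty\le N^{-\phi/2}$.

\begin{lemma}\label{row}
Let $H$ be regular with bounded entries, possibly with one entry and its transpose set to zero. Let $u$ be flat and $z\in\cZ$. Let $\Omega$ be an event on which $\|Ru\|\le N^{1/2+C\tau}\Psi$. Then
\[
\mathbf 1_\Omega\|Ru\|_\infty\preceq N^{-\phi/2},\qquad\big(\E\mathbf 1_\Omega|(Ru)_a|^4\big)^{1/4}\preceq|u_a|+\Psi .
\]
\end{lemma}

\begin{proof}
Let $f=R^{(a)}u$, where $R^{(a)}$ is the resolvent of the minor without row and column $a$. Then $f$ is independent of row $a$, and
\[
(Ru)_a=R_{aa}\Big(u_a+\sum_{k\ne a}H_{ak}f_k\Big),\qquad f=Ru-\frac{(Ru)_a}{R_{aa}}Re_a .
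\]
Put $\mu=\|Ru\|_\infty$. By \eqref{apr}, on $\Omega$ we have $\|f\|_\infty\preceq\mu$ and $\|f\|\preceq N^{1/2}\Psi(1+\mu)$. Bernstein's inequality bounds the sum by $N^{-\phi}\|f\|_\infty+N^{-1/2}\|f\|$ in the sense of $\preceq$. So on $\Omega$
\[
\mu\preceq N^{-\phi/2}+N^{-\phi}\mu+\Psi(1+\mu),
\]
which gives the first claim.

Consequently, up to a negligible event, $\Omega$ is contained in $\{\|f\|\le N^{1/2+C\tau}\Psi\}$. The latter event is independent of row $a$. Given $f$, the fourth moment of the sum is at most $CN^{-2}\|f\|^4\log N$. This gives the second claim.
\end{proof}

\subsection{Removing a small block}
Put $\omega=N^{1/10}$. Consider
\[
Y=\begin{pmatrix}P&Q^*\\Q&Y'\end{pmatrix},\qquad V=\begin{pmatrix}V_1\\V_2\end{pmatrix},\qquad R'=R_{Y'},
\]
where $P$ has size $n\le N^{6\phi}$ and $V$ is an isometry. The next lemma is deterministic.

\begin{lemma}\label{schur}
Suppose that $P=P_0+P_1$ with self-adjoint summands, $\|P_0\|\le1/4$ and $\|P_0V_1\|+\|P_1\|\le\omega N^{-1/2}$. Suppose that $\|Q^*R'Q-g\|+\|Q^*R'V_2\|\le\omega\Psi$ on $\cZ$. Then on $\cZ$
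\begin{align}
V^*(R_Y-g)V={}&g^2(V_1^*PV_1+V_2^*QV_1+V_1^*Q^*V_2)+g^3V_1^*(Q^*Q-I)V_1\notag\\
&+(V_2^*+gV_1^*Q^*)(R'-g)(V_2+gQV_1)+O(N^{-1/8}\Psi),\label{lin}
\end{align}
and $|\cN_Y^y-\cN_{Y'}^y|\le N^{-1/8}$ on $\cE$ for $y\in\{\eta,\ell\}$. If moreover $\lambda_1(Y')<x_0$ and the bound on $Q^*R'Q$ holds at $x_0$, then $\lambda_1(Y)<x_0$.
\end{lemma}

\begin{proof}
The upper left block of $R_Y$ is $R_{11}=(g^{-1}-T)^{-1}$, where $T=P+Q^*R'Q-g$. We have $\|R_{11}\|\le2$ and $\|TV_1\|+\|V_1^*T\|\le C\omega\Psi$. Insert
\[
R_{11}=g+gR_{11}T=g+gTR_{11}=g+g^2T+g^2TR_{11}T
\]
into
\[
V^*R_YV=V_2^*R'V_2+(V_1^*+V_2^*R'Q)R_{11}(V_1+Q^*R'V_2).
\]
This gives \eqref{lin} with error $O(\omega^2\Psi^2)$.

At an edge point $g=1+O(\sqrt{\kappa_0})$. So the numerical range of $g^{-1}-T$ has real part at least $1/2$ and imaginary part $O(\omega N^{-1/3})$. By \eqref{logdet}, $|L_Y-L_{Y'}|\le Cn\omega N^{-1/3}$. For the last claim, note that the Schur complement $g^{-1}-T$ is positive definite at $x_0$.
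\end{proof}

\subsection{The reference matrix}
Let $\Gamma(z)=J^*R_G(z)J$, and let $\wh K$ be the function \eqref{herg} of $(\wh X,J)$. Then
\begin{equation}\label{Khat}
\wh K=z-T_1-B\,\Gamma(I-T_3\Gamma)^{-1}B .
\end{equation}
Whenever $\varepsilon:=\|\Gamma-g\|+\sum_j\|T_j\|$ is small, this gives
\begin{equation}\label{Kexp}
\wh K=g^{-1}-T_1-gT_2-g^2T_3-(\Gamma-g)+O(\varepsilon^2).
\end{equation}
If $X$ is Gaussian, invariance shows that $\wh X+J\Theta J^*$ and $X+V\Theta V^*$ have the same eigenvalue distribution. We write $\wh X^G$ for the reference matrix in this case.

\begin{lemma}\label{reflem}
With high probability the following hold. The matrix $\wh X$ is admissible, and $|\cN^y_{\wh X}-\cN^y_G|\le N^{-1/8}$ on $\cE$ for $y\in\{\eta,\ell\}$. On $\cZ$,
\begin{equation}\label{Rhat}
J^*(R_{\wh X}-g)J=g^2T_1+g^3T_2+g^4T_3+g^2(\Gamma-g)+O(N^{-1/8}\Psi).
\end{equation}
Finally,
\begin{equation}\label{Kapr}
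\|\wh K(z)-1/g(z)\|\le N^{\tau/2}\Psi(z)\quad\text{for }z\in\{2+t,\,2+it\},\ \kappa_0\le t\le1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Tbound} below, $\sum_j\|T_j\|\le N^{-1/2+\tau/4}$ with high probability. So \eqref{Rhat} and \eqref{Kapr} follow from \eqref{Kexp} and Proposition \ref{iso}. By \eqref{logdet},
\[
L_{\wh X}-L_G=\Im\Tr\big(\log\wh K+\log(\Gamma^{-1}-T_3)-\log\Gamma^{-1}\big).
\]
At an edge point the three matrices are $I+O(N^{-1/4})$, which gives the bound on $\cN$.

At $x_0$ we have $\|T_3\|\|\Gamma\|<1$ and $\wh K>0$, so $\lambda_1(\wh X)<x_0$. Building $\wh X^G$ from the same $G$, we get $\|\wh X\|\le\|\wh X^G\|+o(1)\le11/5$. The other requirements follow from \eqref{rig} for $G$ and from $\lambda_j(\wh X)\ge\lambda_{j+r}(G)$.
\end{proof}

\section{Fluctuations of bilinear forms}

For a matrix $U$ with at most $2r$ columns, let $\cO(Y,U)$ be the real vector that lists the entries of
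\[
\Psi(z)^{-1}U^*(R_Y(z)-g(z))U\quad(z\in\cZ)\qquad\text{and}\qquad\cN_Y^y(E)\quad(E\in\cE,\ y\in\{\eta,\ell\}).
\]
We call these the resolvent coordinates and the counting coordinates. There are at most $N^{4\tau}$ of them. Let $s(T)$ be the vector with resolvent coordinates $\Psi^{-1}g^4T$ and zero counting coordinates.

Put $c_0=\phi/20$. We write $\xi\approx\xi'$ if the two vectors can be coupled so that $\|\xi-\xi'\|_\infty\le N^{-c_0+C\tau}$ with high probability. By Strassen's theorem, this means that
\[
\P(\xi'\in\mathcal A)\le\P\big(\operatorname{dist}_\infty(\xi,\mathcal A)\le N^{-c_0+C\tau}\big)+o(1)
\]
uniformly in Borel sets $\mathcal A$. The relation is transitive. It may be checked conditionally on any random variable, uniformly on a set of values of high probability.

\begin{proposition}\label{flat}
Let $H$ be regular with bounded entries, let $M_3$ be the third moment matrix of $\sqrt NH$, and let $G$ be Gaussian of the same size. Uniformly in deterministic $U$ with flat columns,
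\[
\cO(H,U)\approx\cO(G,U)+s,\qquad s:=s(N^{-3/2}U^*M_3U).
\]
\end{proposition}

\begin{proof}
We drop $U$ from the notation. Since $\|M_3\|_{\HS}\le CN$, the vector $s$ is bounded. By Proposition \ref{iso}, with high probability $\cO(G)+s$ lies in a set $\mathcal B$ on which all resolvent coordinates are at most $N^{C\tau}$.

Given $\mathcal A$, convolve the indicator of the $N^{-c_0}$-neighborhood of $\mathcal A\cap\mathcal B$ with a product bump function of width $N^{-c_0}$. The result $F$ takes values in $[0,1]$, equals $1$ on $\mathcal A\cap\mathcal B$, and vanishes at distance more than $2N^{-c_0}$ from that set. Its first four derivatives, as multilinear forms on $\ell^\infty$, are bounded by $\Lambda:=N^{4c_0+C\tau}$. It suffices to prove
\begin{equation}\label{goal}
\E F(\cO(H))-\E F(\cO(G)+s)\preceq\Lambda N^{-\phi/2}.
\end{equation}
If $F(\cO(Y))\ne0$, then every column $u$ of $U$ and every $z\in\cZ$ satisfy
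\begin{equation}\label{ward}
\|R_Yu\|^2=\frac{|\Im u^*R_Yu|}{|\Im z|}\le N^{1+C\tau}\Psi^2 .
\end{equation}
For a given resolvent $R$ we use the notation
\[
x_a(z)=\sum_u\big(|(R(z)u)_a|+|(R(\bar z)u)_a|\big),\qquad w_a=\sum_u|u_a|,
\]
with sums over the columns of $U$. Note that $w_a\preceq N^{-\phi/2}$, $\sum_aw_a^2\preceq1$ and $\sum_a(w_a+\Psi)^2\preceq N\Psi^2$.

\emph{Step 1: from heavy tails to light tails.}
By Lemma \ref{match} there is a regular matrix $H^1$, with entries bounded by $CN^{-1/2}$, whose off-diagonal entries have the same mixed moments up to order three as those of $H$. We take its diagonal entries symmetric, with the Gaussian variance.

Replace the entries of $H$ by those of $H^1$ one at a time. At the step $a<b$ the two matrices have the form $H^0+\Delta$, where $\Delta=he_ae_b^*+\bar he_be_a^*$. Here $H^0_{ab}=0$, and $h$ is independent of $H^0$ and has one of two laws. Let $R=R_{H^0}$. Let $\Omega$ be the event that $H^0$ satisfies the first two bounds in \eqref{apr} and the bound \eqref{ward}, with suitably enlarged constants.

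Both matrices $H^0+\Delta$ are regular. If $F(\cO(H^0+\Delta))\ne0$, then \eqref{ward}, Lemma \ref{row} for $H^0+\Delta$, and \eqref{upd} show that $\Omega$ holds, up to a negligible event. So we may insert $\mathbf 1_\Omega$ in both expectations. Note that $\Omega$ depends only on $H^0$.

On $\Omega$ write $\xi:=\cO(H^0+\Delta)-\cO(H^0)=\sum_{k\ge1}\xi_k$, with $\xi_k$ homogeneous of degree $k$ in $(h,\bar h)$. For the resolvent coordinates this is \eqref{neu}. For the counting coordinates use
\[
L_{H^0+\Delta}-L_{H^0}=-\sum_{k\ge1}k^{-1}\Im\Tr(R\Delta)^k .
\]
The trace of $((\Re R)\Delta)^k$ is real. At edge points the $2\times2$ block of $\Im R$ is at most $C|\Im z|\max_a\|Re_a\|^2\preceq N^{-1/3}$. Therefore
\begin{equation}\label{xi}
\|\xi_1\|_\infty\preceq|h|\alpha,\qquad\|\xi_k\|_\infty\preceq(C|h|)^k\beta\quad\text{uniformly in }k\ge1,
\end{equation}
where
\[
\alpha=N^{-1/3}+\sum_{z\in\cZ}\Psi^{-1}x_ax_b,\qquad\beta=N^{-1/3}+\sum_{z\in\cZ}\Psi^{-1}(x_a^2+x_b^2).
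\]

Expand $F$ to first order in $\xi-\xi_1$ around $\cO(H^0)+\xi_1$. Then expand $F$ to third order and $F'$ to first order in $\xi_1$. With all derivatives taken at $\cO(H^0)$, we get
\[
F(\cO(H^0)+\xi)=F+F'(\xi_1+\xi_2+\xi_3)+\tfrac12F''(\xi_1,\xi_1)+F''(\xi_1,\xi_2)+\tfrac16F'''(\xi_1,\xi_1,\xi_1)+\mathcal R,
\]
where
\[
\mathcal R\preceq\Lambda|h|^4(\beta^2+\alpha^4+\alpha^2\beta+\alpha\beta+\beta)\preceq\Lambda|h|^4(\alpha^4+\beta^2+\beta).
\]
No smallness of $\xi$ is needed here. The explicit terms form a cubic polynomial in $(h,\bar h)$, so they have the same expectation for both laws. For a diagonal entry we expand only to first order, and the remainder is $\preceq\Lambda|h|^2(\beta^2+\beta)$.

By Lemma \ref{row}, on $\Omega$ we have $x_a\preceq N^{-\phi/2}$, and $\|\mathbf 1_\Omega x_a\|_{L^4}\preceq w_a+\Psi$. These bounds are uniform over the steps. For each $z$ they give
\begin{gather*}
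N^{-2}\sum_{a,b}\Psi^{-4}\,\E\mathbf 1_\Omega x_a^4x_b^4\preceq N^{-2\phi}\Big(\frac{\sum_a(w_a+\Psi)^2}{N\Psi^2}\Big)^2\preceq N^{-2\phi},\\
N^{-1}\sum_a\Psi^{-2}\,\E\mathbf 1_\Omega x_a^4\preceq N^{-\phi},\qquad N^{-1}\sum_a\Psi^{-1}\,\E\mathbf 1_\Omega x_a^2\preceq\Psi .
\end{gather*}
Since $\E|h|^4\preceq N^{-2}$ off the diagonal and $\E h^2\preceq N^{-1}$ on it, summing over all steps yields
\[
\E F(\cO(H))-\E F(\cO(H^1))\preceq\Lambda N^{-\phi}.
\]

\emph{Step 2: the third moment.}
Let $H_t=\sqrt t\,H^1+\sqrt{1-t}\,G$ with independent summands, let $R=R_{H_t}$, and put $f=F(\cO(H_t)+(1-t^{3/2})s)$. Proposition \ref{iso} applies to $H_t$, so $x_a\preceq w_a+\Psi$. By \eqref{neu} this persists when the entry $(a,b)$ is changed by at most $N^{-1/2+\tau}$. Larger changes have negligible probability.

As in \eqref{xi}, the first derivative of $\cO$ in the entry $(a,b)$ is $\preceq\alpha_{ab}$, and the next three are $\preceq\beta_a+\beta_b$, where
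\[
\alpha_{ab}=N^{1/2}w_aw_b+w_a+w_b+N^{-1/3},\qquad\beta_a=N^{1/2}w_a^2+N^{-1/3}.
\]
From $\sum_aw_a^k\preceq N^{-(k-2)\phi/2}$ for $k\ge2$, and $\sum_b\alpha_{ab}\preceq Nw_a+N^{2/3}$, we get
\begin{equation}\label{sums}
N^{-2}\sum_{a,b}(\alpha_{ab}^4+\beta_a^2+\beta_a)\preceq N^{-\phi},\qquad N^{-3/2}\sum_{a,b}(\alpha_{ab}^3+\alpha_{ab}\beta_a)\preceq N^{-\phi/2}.
\end{equation}

Let $\partial_{ab}$ be the derivative in the direction $\Delta=he_ae_b^*+\bar he_be_a^*$, where $h$ is an independent copy of $H^1_{ab}$. Apply the decoupling formula to order three. The second order terms cancel against the Gaussian ones. The first bound in \eqref{sums} controls the remainders, including those from the diagonal. Thus
\[
\frac d{dt}\E f=\frac{\sqrt t}4\sum_{a<b}\E\,\partial_{ab}^3f-\frac{3\sqrt t}2\,\E F'(s)+O(\Lambda N^{-\phi+C\tau}).
\]
The terms of $\partial_{ab}^3f$ containing $F''$ or $F'''$ are controlled by the second bound in \eqref{sums}. Hence \eqref{goal} follows once we show that, in each coordinate,
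\begin{equation}\label{third}
\sum_{a<b}\E_h\,\partial_{ab}^3\cO-6s\preceq N^{-1/6}.
\end{equation}

For a resolvent coordinate, $\partial_{ab}^3(u^*Rv)=6u^*(R\Delta)^3Rv$. Replace the two inner factors $R$ by $g$, using $R_{cd}-g\delta_{cd}\preceq\Psi$. After division by $\Psi$, the total error is
\[
\preceq N^{-3/2}\sum_{a,b}(x_a^2+x_b^2)\preceq N^{1/2}\Psi^2\le N^{-1/6}.
\]
Since $\sum_{a<b}\E_h\Delta^3=N^{-3/2}M_3$, what remains is $6g^2N^{-3/2}\Psi^{-1}u^*RM_3Rv$.

Proposition \ref{iso} shows that $u^*(R-g)M_3v$ and $u^*M_3(R-g)v$ are $\preceq N\Psi$. Applied to the coordinate vectors and to the rows of $M_3$, it gives $\|(R-g)^*u\|\preceq N^{1/2}\Psi$ and $\|M_3(R-g)v\|\preceq N\Psi$. Therefore
\[
u^*RM_3Rv-g^2u^*M_3v\preceq N\Psi+N^{3/2}\Psi^2 ,
\]
which proves \eqref{third} for these coordinates.

For a counting coordinate, $\partial_{ab}^3\log\det(z-H_t)=-2\Tr(R\Delta)^3$. Its monomials are $R_{ab}^3$, $R_{aa}R_{bb}R_{ab}$, and the same with $a,b$ exchanged. Replacing the first by $0$ and the second by $g^2R_{ab}$ costs $N^{-3/2}N^2\Psi^2\le N^{-1/6}$ in total. For bounded deterministic $c_{ab}$, Proposition \ref{iso} gives $\sum_{b>a}c_{ab}R_{ab}\preceq N^{1/2}\Psi$, and likewise for $R_{ba}$. So the remaining sum is $\preceq\Psi$. This proves \eqref{third}.
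\end{proof}

We turn to arbitrary $V$. By Lemma \ref{trunc} we may and do assume from now on that $X=H+D$. Here $H$ is regular with bounded entries, $M_3$ is the third moment matrix of $\sqrt NH$, and $D$ is supported on $\mathcal I\times\mathcal I$ for a small random set $\mathcal I$.

\begin{proposition}\label{gen}
With high probability $X$ is admissible. Moreover, $\cO(X,V)\approx\cO(\wh X,J)$.
\end{proposition}

\begin{proof}
Let $S$ be the union of $\mathcal I$ and the set of rows of $V$ of norm greater than $N^{-\phi/2}$. By Lemma \ref{trunc}, with high probability $n:=|S|\le N^{5\phi}$ and the rows of $V$ indexed by $\mathcal I$ have total squared norm at most $N^{-1+5\phi}$. Condition on such an $\mathcal I$.

\emph{Step 1: making the complement of $S$ Gaussian.}
Decompose $X$ and $V$ as in Lemma \ref{schur}, with the first block indexed by $S$. Take $P_0=D$ and $P_1=H_{SS}$. The lower block $H'$ is regular and independent of $(P,Q)$. Let $\wt X=\wt H+D$ be obtained from $X$ by replacing $H'$ with an independent Gaussian matrix $G'$.

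With high probability the columns of $U=(V_2,QV_1)$ are flat. For $V_2$ this is the definition of $S$. For $QV_1$ it follows from Bernstein's inequality and $\E\|Q^*Q-I\|_{\HS}^2\preceq n^2/N$. Proposition \ref{flat}, applied conditionally on $(P,Q)$, gives
\begin{equation}\label{cond}
\cO(H',U)\approx\cO(G',U)+s(N^{-3/2}U^*M_3'U),
\end{equation}
where $M_3'$ is the lower block of $M_3$. In particular, as in \eqref{ward}, $\|R'V_2\|_{\HS}^2\le N^{1+C\tau}\Psi^2$ on $\cZ$ with high probability.

We check the hypotheses of Lemma \ref{schur}. We have $\E\|P_1\|_{\HS}^2\le Cn^2/N$, and the bounds on $P_0$ hold by the choice of $\mathcal I$ and Lemma \ref{trunc}. Averaging over $Q$ only,
\begin{gather*}
\E_Q\big\|Q^*R'Q-N^{-1}(\Tr R')I\big\|_{\HS}^2\le Cn^2N^{-2}\|R'\|_{\HS}^2\log N,\\
\E_Q\|Q^*R'V_2\|_{\HS}^2\le nN^{-1}\|R'V_2\|_{\HS}^2 .
\end{gather*}
By \eqref{apr} and Markov's inequality, the hypotheses hold with high probability for both $X$ and $\wt X$, including the one at $x_0$. Together with \eqref{rig} for $H'$, interlacing, and $\|X\|\le\|H\|+\|D\|$, this shows that $X$ is admissible with high probability. The same is true of $\wt X$.

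The first line of \eqref{lin} depends only on $(P,Q)$. The second line is linear in $U^*(R'-g)U$, with bounded coefficients. Next, $\E\|M_3'QV_1\|_{\HS}^2\le CrN$, and the rows of $M_3$ indexed by $S$ have Hilbert--Schmidt norm $O(\sqrt{nN})$. Hence, with high probability,
\[
N^{-3/2}(V_2^*+gV_1^*Q^*)M_3'(V_2+gQV_1)=T_3+O(N^{-3/4}).
\]
So \eqref{cond} and Lemma \ref{schur} give
\begin{equation}\label{ag}
\cO(X,V)\approx\cO(\wt X,V)+s(T_3).
\end{equation}

Let $\wt T_1,\wt T_2$ be defined from $\wt X$ as $T_1,T_2$ are from $X$. Let $j\in\{1,2\}$ and $\|Y\|\le11/5$. The average of $z^{j+1}V^*R_Y(z)V$ over the $m$ points on $|z|=3$ is $V^*Y^jV+O(N^{-2})$. The average of $z^{j+1}g^4$ is $O(N^{-2})$, since $g^4=O(z^{-4})$ at infinity. Thus \eqref{ag} implies
\begin{equation}\label{TT}
\sqrt N(T_1,T_2)\approx\sqrt N(\wt T_1,\wt T_2).
\end{equation}

\emph{Step 2: using invariance.}
Choose an $r$-dimensional subspace of $\F^{S^c}$ that contains the columns of $V_2$. Let $\Pi$ be the projection onto its sum with $\F^S$. Decompose $\wt X$ anew with respect to $\Pi$, and call the blocks $\wt P$, $\wt Q$ and $G''$. By invariance of $G'$, the block $G''$ is Gaussian of size $N-n-r$ and is independent of $(\wt P,\wt Q)$. The range of $V$ now lies in the first block.

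The matrix $\wt H$ is regular, and $\wt Q^*\wt Q=\Pi\wt H^2\Pi-(\Pi\wt H\Pi)^2$. By Lemma \ref{mom}, with high probability
\[
\|\Pi\wt H\Pi\|+\|\wt Q^*\wt Q-I\|\le N^{-1/2+1/20}.
\]
Proposition \ref{iso} gives $\|\wt Q^*(R_{G''}-g)\wt Q\|\preceq(n+r)\Psi$. So Lemma \ref{schur} applies again, with $P_0=D$ and with no second component of $V$.

We have $V^*(\wt Q^*\wt Q-I)V=\wt T_2-V^*\wt P^2V=\wt T_2+O(\omega^2/N)$. Also $\wt QV=U_0(I+O(\omega N^{-1/2}))$ for an isometry $U_0$ that depends only on $\wt Q$. Hence on $\cZ$
\[
V^*(R_{\wt X}-g)V=g^2\wt T_1+g^3\wt T_2+g^2U_0^*(R_{G''}-g)U_0+O(N^{-1/8}\Psi),
\]
and the counting coordinates of $\wt X$ and $G''$ differ by at most $N^{-1/8}$. By invariance, $\cO(G'',U_0)$ is independent of $(\wt T_1,\wt T_2)$ and has the law of $\cO(G'',J)$.

Finally, apply Lemma \ref{schur} to the matrix $G$ of size $N-r$, removing its last $n$ rows and columns. The hypotheses are checked as in Step 1. This gives $\cO(G'',J)\approx\cO(G,J)$, and the right side no longer involves $\mathcal I$.

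Combine this with \eqref{ag} and \eqref{TT}. We find that $\cO(X,V)$ is $\approx$ to the vector with resolvent coordinates
\[
\Psi^{-1}\big(g^2T_1+g^3T_2+g^4T_3+g^2(\Gamma-g)\big)
\]
and counting coordinates $\cN^y_G(E)$, where $G$ is independent of $(T_1,T_2)$. By Lemma \ref{reflem}, this vector is $\approx\cO(\wh X,J)$.
\end{proof}

\section{Proofs of the main results}

\begin{lemma}\label{det}
Let $Y,\wh Y$ be admissible, let $V,\wh V$ be isometries with $r$ columns, and let $K,\wh K$ be the functions \eqref{herg}. Assume \eqref{Kapr} and the following, for some $0\le d\le N^{-1/3}$:
\begin{enumerate}
\item $|\cN^\eta_Y-\cN^\eta_{\wh Y}|\le N^{-10\tau}$ on $\cE$, and $\|K-\wh K\|\le N^{-10\tau}\Psi$ at the edge points;
\item $\|K(x)-\wh K(x)\|\le N^{-10\tau}\Psi(x)+d$ for all real $x\ge2+2\kappa_0$.
\end{enumerate}
Then for every $\Theta$ and every $i\le N^{\tau/10}$,
\[
\big|\lambda_i(Y+V\Theta V^*)-\lambda_i(\wh Y+\wh V\Theta\wh V^*)\big|\le CN^{-\tau}\sigma_i+Cd\,\delta_i .
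\]
\end{lemma}

\begin{proof}
By \eqref{herg}, both $\Im\wh K(z)/\Im z$ and, for real $z$, $\wh K'(z)$ are equal to $I+\int|z-\lambda|^{-2}d\wh\nu(\lambda)$. If $|z-2|\le4t$, then $|z-\lambda|\le5|2+it-\lambda|$ for all real $\lambda$. By \eqref{Kapr}, $\Im\wh K(2+it)\ge c\sqrt t$ for $\kappa_0\le t\le1$. It follows that
\begin{equation}\label{low}
\Im\wh K\ge N^{-1/3-3\tau}\ \text{ at edge points},\qquad\wh K'(x)\ge c\,\kappa(x)^{-1/2}\ \text{ for }x\ge2+\kappa_0 .
\end{equation}
Call the two deformed matrices $M$ and $\wh M$, and put $x=\min\{\lambda_i(M),\lambda_i(\wh M)\}$. By interlacing, $x\ge2-\kappa_0$.

\emph{Case 1: $x\le2+2\kappa_0$.}
At an edge point, every $K_s$ on the segment from $\wh K$ to $K$ satisfies $\Im K_s\ge\frac12N^{-1/3-3\tau}$. Hence $\|(K_s-\Theta)^{-1}\|\le2N^{1/3+3\tau}$ for every self-adjoint $\Theta$. Integrating along the segment gives
\[
|\Tr\log(K-\Theta)-\Tr\log(\wh K-\Theta)|\le2rN^{-7\tau}.
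\]
Use this for the given $\Theta$ and for $\Theta=0$. By \eqref{logdet} and (1), $|\cN^\eta_M-\cN^\eta_{\wh M}|\le N^{-6\tau}$ on $\cE$.

Suppose that the two eigenvalues differ by more than $3\ell$. Choose $E\in\cE\cap[x+\ell,x+2\ell]$. The matrix with the larger $i$-th eigenvalue has
\[
\cN^\eta(E)\ge i\,\chi(-\ell/\eta)=i-o(1).
\]
The other matrix has
\[
\cN^\eta(E)\le i-1+C(\eta/\ell)^3\cN^\ell(E)=i-1+o(1),
\]
because $\cN^\ell(E)\le N^{2\tau}+r$ by interlacing. This is a contradiction. So the difference is at most $3\ell\le3N^{-\tau}\sigma_i$.

\emph{Case 2: $x>2+2\kappa_0$.}
Put $h=C_1\sqrt{\kappa(x)}\,(N^{-10\tau}\Psi(x)+d)$ with a large constant $C_1$. Then $h\le\kappa(x)$. By (2) and \eqref{low},
\[
K(x+h)\ge\wh K(x)\qquad\text{and}\qquad\wh K(x+h)\ge K(x).
\]
One of $M,\wh M$ has fewer than $i$ eigenvalues above $x$. By \eqref{count}, the other has fewer than $i$ eigenvalues above $x+h$. So the difference is at most $h$.

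Since $\lambda_i(\wh M)\ge x$, formula \eqref{count} also shows that $i\le r$ and that $\theta_i$ is at least the smallest eigenvalue of $\wh K(x)$. By \eqref{Kapr} and monotonicity, $\theta_i\ge1+c\sqrt{\kappa(x)}$. Thus $\sqrt{\kappa(x)}\le C\delta_i$, and $h\le CN^{-10\tau}\sigma_i+Cd\,\delta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extend the coupling of Proposition \ref{gen} to a coupling of $X$ and $\wh X$. With high probability both matrices are admissible and \eqref{Kapr} holds. By \eqref{Rhat}, the matrix $J^*R_{\wh X}J$ is $g+o(1)$ on $\cZ$. So, for $\tau$ small, $\|K-\wh K\|\le N^{-11\tau}\Psi$ on $\cZ$, and condition (1) of Lemma \ref{det} holds.

By \eqref{herg}, $K-\wh K$ is analytic and bounded by $CN$ on each disc $|z-2-t|\le5t/8$ with $t$ as in \eqref{circ}. The same holds on $|z|\ge12/5$, including $\infty$. Apply Lemma \ref{interp} with $z=2+t+tw/2$ and with $z=3/w$. This gives condition (2) with $d=0$ on the intervals $[2+5t/8,2+11t/8]$ and $[4,\infty)$, which cover $[2+2\kappa_0,\infty)$. Lemma \ref{det} proves the theorem with $c=\tau/10$.
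\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Build $\wh X$ and $\wh X^G$ from the same $G$. With high probability $\|\Gamma\|\le2$ on $[x_0,\infty)$ and at the edge points. There, by \eqref{Khat} and \eqref{Tbound}, the two functions $\wh K$ differ by at most some $d=O_P(\sqrt{m_4/N})$. At the edge points $d\le N^{-10\tau}\Psi$ with high probability. Lemma \ref{reflem} supplies the other hypotheses of Lemma \ref{det}, and $d\,\delta_i=O_P(\sqrt{m_4\delta_i})\,\sigma_i$. Together with Theorem \ref{main} this proves the first statement.

In the second statement $\delta_i=O(N^{-1/3})$, so $m_4\delta_i\to0$ and $\sigma_i\asymp N^{-2/3}$. For $X^G+A$ the convergence is the main theorem of \cite{BV} on additive perturbations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{out}]
By Theorem \ref{main} it suffices to treat $\wh X+J\Theta J^*$. For $i\le p$ put $t_i=\rho_i-2$ and $\Psi_i=\Psi(\rho_i)$. Then
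\[
\min(t_i,1)\asymp\delta_i^2,\qquad\Psi_i\asymp(N\delta_i)^{-1/2},\qquad\Psi_i/\delta_i\to0 .
\]
Let $N'=N-r$, let $\mu_a$ be the eigenvalues of $G$, and let $g_N(z)=\Tr R_G(z)/N'$. Since $N^{2/3}(\mu_1-2)$ is tight, $\mu_1\le2+t_i/8$ with high probability. We claim that
\begin{equation}\label{sN}
\sup_{|z-\rho_i|\le t_i/2}|g_N(z)-g(z)|=o_P(\Psi_i).
\end{equation}
For $t_i\ge N^{-1/2}$ this follows from rigidity. For smaller $t_i$ we use the bound
\[
\E|g_N(z)-g(z)|\le\frac C{N|\Im z|}\qquad\text{for $z$ near }2,
\]
from \cite[Theorem 1.1 and the remarks following it]{BMP}. The function $|g_N-g|^{1/2}$ is subharmonic, and $|\Im z|^{-1/2}$ is integrable on the circle $|z-\rho_i|=3t_i/4$. So the supremum is $O_P(1/(Nt_i))=o_P(\Psi_i)$.

The eigenvectors of $G$ are Haar distributed and independent of the eigenvalues. Let $\gamma_a$ be independent standard Gaussian vectors in $\F^r$, and put $\Sigma=\sum_a\gamma_a\gamma_a^*/N'$ and $f_z(\mu)=(z-\mu)^{-1}-g_N(z)$. Jointly in $z$ we can write
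\[
\Gamma(z)-g_N(z)=\Sigma^{-1/2}\Big(\frac1{N'}\sum_af_z(\mu_a)(\gamma_a\gamma_a^*-I)\Big)\Sigma^{-1/2},
\]
and $\Sigma\to I$ in probability. Each $\gamma_a\gamma_a^*-I$ has the covariance of $Z_2$. By \eqref{sN} and Cauchy's estimate,
\begin{align*}
\frac1{N'}\sum_af_{\rho_i}(\mu_a)f_{\rho_j}(\mu_a)&=\frac{g_N(\rho_i)-g_N(\rho_j)}{\rho_j-\rho_i}-g_N(\rho_i)g_N(\rho_j)\\
&=\sum_{k\ge2}(\theta_i\theta_j)^{-k}+o_P(N\Psi_i\Psi_j),
\end{align*}
where the quotient is a derivative if $\rho_i=\rho_j$. Indeed, for $t_j\ge t_i$ the error in the quotient is $o_P(\Psi_i/t_j)$, and $Nt_j\Psi_j\to\infty$. Also $\max_a|f_{\rho_i}(\mu_a)|\le C/t_i=o(N\Psi_i)$ with high probability.

Apply Lyapunov's theorem conditionally on the $\mu_a$, along subsequences on which the normalized covariances converge. It gives a coupling, independent of $(T_1,T_2)$, under which
\begin{equation}\label{clt}
\Gamma(\rho_i)-\theta_i^{-1}=N^{-1/2}\sum_{k\ge2}\theta_i^{-k}Z_k+o_P(\Psi_i),\qquad i\le p .
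\end{equation}
For $|z-\rho_i|\le t_i/2$, the conditional second moment of the sum in the formula for $\Gamma$ is at most $C|g_N'(\rho_i)|/N=O_P(\Psi_i^2)$. By Cauchy's formula, $\Gamma-g=O_P(\Psi_i)$ and $(\Gamma-g)'=O_P(\Psi_i/t_i)$ uniformly on $|z-\rho_i|\le t_i/8$.

Put $\varepsilon_i=\Psi_i+\sqrt{m_4/N}$. Then $\varepsilon_i=o(\delta_i)$ and $\varepsilon_i^2/\delta_i=o(\Psi_i)$. Near $\rho_i$ we have $|g'|\le C/\delta_i$ and $|(1/g)''|\le C/\delta_i^3$, and $(1/g)'(\rho_i)=(1-\theta_i^{-2})^{-1}$. Hence \eqref{Kexp} and \eqref{clt} give, for each fixed $L$ and uniformly in real $x$ with $|x-\rho_i|\le L\delta_i\varepsilon_i$,
\[
\Theta-\wh K(x)=\Theta_i-\theta_i-\frac{x-\rho_i}{1-\theta_i^{-2}}+o_P(\Psi_i).
\]
With high probability these $x$ exceed $\lambda_1(G+JT_3J^*)$, since $x>\mu_1$ and $\|T_3\|\|\Gamma(x)\|<1$. So \eqref{count} applies.

By Weyl's inequality, $\lambda_i(\Theta_i)-\theta_i=O_P(\varepsilon_i)$. For fixed $\epsilon>0$, the $i$-th eigenvalue of $\Theta-\wh K(x)$ therefore changes sign, with high probability, between the two points
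\[
x=\rho_i+(1-\theta_i^{-2})\big(\lambda_i(\Theta_i)-\theta_i\pm\epsilon\Psi_i\big).
\]
So $\lambda_i(\wh X+J\Theta J^*)$ lies between them. Since $(1-\theta_i^{-2})\Psi_i\asymp\sigma_i$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nec}]
We may assume $L>0$. Along a subsequence, $\P(|X_{12}|>L+1)\ge cN^{-2}$ for some $c>0$. Split the indices into $k+r$ groups of nearly equal size. With probability bounded below, every group contains a pair $a<b$ with $|X_{ab}|>L+1$. Select the first such pair in each group.

The selection is independent of the diagonal entries and of the entries between different groups. So the principal submatrix on the selected indices is, up to $o_P(1)$, a direct sum of $k+r$ blocks of size two, each with an eigenvalue above $L+1$. By interlacing, $\lambda_k(X+A)\ge\lambda_{k+r}(X)>L$ with probability bounded below.
\end{proof}

\section{Appendix}

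\begin{lemma}\label{mom}
Let $H$ be regular of size $N$, with $\E|H_{ab}|^4\le\mathfrak m/N^2$ for $a<b$. For deterministic unit vectors $u,v$,
\[
\E|u^*Hv|\le CN^{-1/2},\qquad\E|u^*(H^2-I)v|\le C\sqrt{\mathfrak m/N}.
\]
\end{lemma}

\begin{proof}
The first bound is a variance computation. For the second, let $H_d$ be the diagonal part of $H$. Since $\E\|H_du\|^2\le C/N$, the terms containing $H_d$ contribute $O(N^{-1/2})$. Up to $O(1/N)$, the rest is
\[
\sum_{a,b,c\text{ distinct}}\bar u_aH_{ab}H_{bc}v_c+\sum_{a<b}(\bar u_av_a+\bar u_bv_b)\Big(|H_{ab}|^2-\frac1N\Big).
\]
A term of the first sum is correlated only with itself and with its reversal, so that sum has variance at most $2/N$. The second sum has variance at most $C\mathfrak m/N$.
\end{proof}

\begin{lemma}\label{match}
Let $\xi$ be $\F$-valued and centered, with $\E|\xi|^2=1$ and $\E|\xi|^3\le C$, and with $\E\xi^2=0$ if $\F=\C$. There is an $\F$-valued variable, bounded by a constant depending only on $C$, with the same mixed moments up to order three.
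\end{lemma}

\begin{proof}
A two-point law does this in the real case. In the complex case take $\sum_{j=0}^3\xi_je^{ij\pi/4}$, where the $\xi_j$ are independent centered real two-point variables with variance $1/4$ and third moments $c_j$. The second moments match. The third moments are $\sum_jc_je^{ikj\pi/4}$ for $k=\pm1,\pm3$. This is an invertible Vandermonde system, and its solution is real and bounded.
\end{proof}

\begin{lemma}\label{interp}
Let $f$ be matrix valued, analytic and bounded by $CN$ on $|w|\le5/4$. Suppose that $\|f\|\le\varepsilon$ at $m\ge\log^2N$ equally spaced points of the unit circle. Then $\|f\|\le4\varepsilon+N^{-2}$ on $|w|\le3/4$ for large $N$.
\end{lemma}

\begin{proof}
The Taylor coefficients satisfy $\|f_j\|\le CN(4/5)^j$. Averaging $w^{-j}f(w)$ over the $m$ points gives $\|f_j\|\le\varepsilon+CN(4/5)^m$ for $j<m$. Now sum the Taylor series.
\end{proof}

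\subsection{Removal of large entries}

\begin{lemma}\label{trunc}
On an extended probability space, $X=H+D+\mathcal R$, where the following hold.
\begin{enumerate}
\item $H$ is regular with bounded entries, and $\E|H_{ab}|^4\le Cm_4/N^2$ for $a<b$. The third moment matrix of $\sqrt NH$ differs entrywise from $M_3$ by $O(N^{-1/4})$.
\item There is a random set $\mathcal I$, independent of $H$, with $\P(a\in\mathcal I)\le CN^{-1+4\phi}$ for all $a$. The matrix $D$ is supported on $\mathcal I\times\mathcal I$. Given $\mathcal I$, the pair $(D,H_{\mathcal I\mathcal I})$ is independent of the other entries of $H$.
\item $\|D\|\to0$ in probability, and $\|\mathcal R\|\le N^{-9/10}$ with high probability.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=N^{1/2-\phi}$. Write $W_{ab}=(1-\iota_{ab})W^s_{ab}+\iota_{ab}W^l_{ab}$ with independent variables. Here $\iota_{ab}$ is Bernoulli with parameter $\P(|W_{ab}|>q)$, and $W^s_{ab}$ and $W^l_{ab}$ have the laws of $W_{ab}$ conditioned on $|W_{ab}|\le q$ and on $|W_{ab}|>q$. Let $D_{ab}=N^{-1/2}\iota_{ab}(W^l_{ab}-W^s_{ab})$, and let $\mathcal I$ be the set of rows in which some $\iota_{ab}$ equals one. By \eqref{H1}, $\P(\iota_{ab}=1)$ is at most $Cq^{-4}$ off the diagonal and at most $Cq^{-2}$ on it. This gives the bound in (2).

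For $a<b$ and $k\le3$, the moments of order $k$ of $W^s_{ab}$ and $W_{ab}$ differ by $O(q^{k-4})$. Center $W^s_{ab}$ and apply a real-linear map of the form $I+O(q^{-2})$ to restore the second moments exactly. On the diagonal, only center, which is a shift by $O(1/q)$. Call the result $\sqrt NH$. Then (1) and (2) hold.

The mean of $\mathcal R=N^{-1/2}W^s-H$ has norm $O(N^{-1+3\phi})$. Its centered part has norm $O(q^{-2}\log N)$ with high probability, by the matrix Bernstein inequality. With probability $1-O(N^{-1+8\phi})$, no row contains two off-diagonal $\iota_{ab}$ equal to one. On that event $\|D\|\le2\max|X_{ab}|+2N^{-\phi}$, which tends to zero by \eqref{H2}.
\end{proof}

Replace $X$ by $H+D$, and $M_3$ by the third moment matrix of $\sqrt NH$. With high probability this changes $X$, the $T_j$ and $\wh X$ by $O(N^{-3/4})$ in norm. By Weyl's inequality and $\sigma_i\ge N^{-2/3}$, none of the theorems is affected. This justifies the reduction made in Section 3.

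Finally, $\mathcal I$ is independent of $H$. So the rows of $V$ and of $HV$ indexed by $\mathcal I$ have total squared norm at most $N^{-1+5\phi}$ with high probability. Hence $D$ contributes $O(N^{-1+5\phi})$ to $T_1$ and $T_2$. Lemma \ref{mom} and $\|M_3\|\le CN$ now give
\begin{equation}\label{Tbound}
\|T_1\|+\|T_2\|+\|T_3\|=O_P\big(r^2\sqrt{m_4/N}\big).
\end{equation}

\begin{thebibliography}{99}

\bibitem{BBP} J. Baik, G. Ben Arous, and S. P\'ech\'e, {\em Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. 33 (2005), 1643--1697.

\bibitem{BWZ} Z. Bao, D. Wang, and Y. Zhu, {\em Eigenvector distribution of random matrices under critical finite-rank deformations}, arXiv:2605.30779.

\bibitem{BN} F. Benaych-Georges and R. R. Nadakuditi, {\em The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices}, Adv. Math. 227 (2011), 494--521.

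\bibitem{BEKYY} A. Bloemendal, L. Erd\H os, A. Knowles, H.-T. Yau, and J. Yin, {\em Isotropic local laws for sample covariance and generalized Wigner matrices}, Electron. J. Probab. 19 (2014), no. 33.

\bibitem{BV} A. Bloemendal and B. Vir\'ag, {\em Limits of spiked random matrices II}, Ann. Probab. 44 (2016), 2726--2769.

\bibitem{BMP} P. Bourgade, K. Mody, and M. Pain, {\em Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022), 1017--1079.

\bibitem{BGS} A. Bykhovskaya, V. Gorin, and S. Sodin, {\em How weak are weak factors? Uniform inference for signal strength in signal plus noise models}, preprint.

\bibitem{CDF1} M. Capitaine, C. Donati-Martin, and D. F\'eral, {\em The largest eigenvalues of finite rank deformation of large Wigner matrices: convergence and nonuniversality of the fluctuations}, Ann. Probab. 37 (2009), 1--47.

\bibitem{CDF} M. Capitaine, C. Donati-Martin, and D. F\'eral, {\em Central limit theorems for eigenvalues of deformations of Wigner matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 48 (2012), 107--133.

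\bibitem{D} S. Diaconu, {\em Finite rank perturbations of heavy-tailed Wigner matrices}, arXiv:2208.02756.

\bibitem{EYY} L. Erd\H os, H.-T. Yau, and J. Yin, {\em Rigidity of eigenvalues of generalized Wigner matrices}, Adv. Math. 229 (2012), 1435--1515.

\bibitem{FP} D. F\'eral and S. P\'ech\'e, {\em The largest eigenvalue of rank one deformation of large Wigner matrices}, Comm. Math. Phys. 272 (2007), 185--228.

\bibitem{GHLZ} R. Geng, Z. He, D.-Z. Liu, and G. Zou, {\em BBP transition for deformed inhomogeneous random matrices}, arXiv:2610.24796.

\bibitem{KKP} A. Khorunzhy, B. Khoruzhenko, and L. Pastur, {\em Asymptotic properties of large random matrices with independent entries}, J. Math. Phys. 37 (1996), 5033--5060.

\bibitem{KY1} A. Knowles and J. Yin, {\em The isotropic semicircle law and deformation of Wigner matrices}, Comm. Pure Appl. Math. 66 (2013), 1663--1749.

\bibitem{KY2} A. Knowles and J. Yin, {\em The outliers of a deformed Wigner matrix}, Ann. Probab. 42 (2014), 1980--2031.

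\bibitem{LS} B. Landon and T. Stojimirovic, {\em Multilevel limits of spiked random matrix corners processes}, arXiv:2608.01531.

\bibitem{LY} J. O. Lee and J. Yin, {\em A necessary and sufficient condition for edge universality of Wigner matrices}, Duke Math. J. 163 (2014), 117--173; arXiv:1206.2251.

\bibitem{LZ} D.-Z. Liu and G. Zou, {\em Edge universality for inhomogeneous random matrices}, preprint (2025).

\bibitem{P} S. P\'ech\'e, {\em The largest eigenvalue of small rank perturbations of Hermitian random matrices}, Probab. Theory Related Fields 134 (2006), 127--173.

\bibitem{PRS} A. Pizzo, D. Renfrew, and A. Soshnikov, {\em On finite rank deformations of Wigner matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 64--94.

\bibitem{RS} D. Renfrew and A. Soshnikov, {\em On finite rank deformations of Wigner matrices II: Delocalized perturbations}, Random Matrices Theory Appl. 2 (2013); arXiv:1203.5130.

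\bibitem{TV} T. Tao and V. Vu, {\em Random matrices: Universality of local eigenvalue statistics up to the edge}, Comm. Math. Phys. 298 (2010), 549--572.

\end{thebibliography}
\end{document}
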